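# Commutators in division algebras of large degree over global fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in a central division algebra of degree at least $10^{16}$ over any global field, every element of reduced trace zero is a single additive commutator. Over global fields this answers a question left open by Amitsur and Rowen, in all but finitely many degrees. We deduce it from a Hasse principle for prescribing the component of a conjugate of a given element along a maximal subfield. The proof is a circle method on Hecke orbits in $\mathrm{SL}_1(D)$, based on the Jacquet–Langlands correspondence and a mean value estimate.

## 1. Introduction.

A square matrix over a field is a commutator $[x,y]=xy-yx$ if and only if its trace vanishes, by theorems of Shoda [Sho36] and Albert–Muckenhoupt [AM57]. Amitsur and Rowen [AR94] studied the same question for a central simple algebra $D$. They proved that every element of reduced trace zero is a sum of two commutators. They also proved that one commutator suffices if the element is noncentral and $D$ is not a division algebra. For division algebras they settled only special cases. See [BM26] for a survey.

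The problem was also studied by M. and S. Rosset [RR94], to whom, as far as we know, the positive answer over local fields is due. Recently Jang [Jan26] found a counterexample of degree four over a field of Laurent series, so the answer depends on the centre. In this paper the centre is a global field.

**Main results.** Let $F$ be a global field of any characteristic, and let $D$ be a central division $F$-algebra of degree $n\ge 10^{16}$.

**Theorem A** (see Section 6)**.** *Every element of $D$ of reduced trace zero has the form $[x,y]$ with $x,y\in D$.*

We have not optimized the bound on $n$. The method needs $n$ to be large, and we do not settle the remaining degrees.

Let $L\subset D$ be a separable maximal subfield. Then $D=L\oplus L^\perp$ for the reduced trace form, and the projection $\mathrm{pr}:D\to L$ plays the role of the diagonal of a matrix. If $L=F[x]$ then $L^\perp=[x,D]$. Theorem A will therefore follow from an arithmetic version of Fillmore's theorem on the diagonals of similar matrices [Fil69].

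Let $G=\mathrm{SL}_1(D)$. Fix $d\in D\setminus F$ and $\lambda\in L$ with $\mathrm{Tr}_{L/F}\lambda=\mathrm{Trd}\,d$. Let $Y\subset G$ be the variety
$$\mathrm{pr}(gdg^{-1})=\lambda ,$$
and let $Y^\circ\subset Y$ be the open subset where the differential of $g\mapsto\mathrm{pr}(gdg^{-1})$ has rank $n-1$.

**Theorem B** (see Section 5)**.** *Assume that the Galois group of $L/F$, acting on the $n$ embeddings of $L$, is doubly transitive and contains an $n$-cycle. Assume that $Y^\circ(F_v)\neq\emptyset$ at every place $v$ where $D$ ramifies. Then $Y^\circ(F)$ is nonempty, and it is dense in $\prod_{v\in S}Y^\circ(F_v)$ for every finite set of places $S$.*

**A circle method on Hecke orbits.** At a split place, unipotent elements make the equations of $Y$ linear. The group $G(F)$ has no nontrivial unipotent elements, so we count solutions with prescribed denominators instead. There are $n-1$ equations, while the number of available elements grows with an exponent proportional to $n^2$. It is thus enough to save a fixed power, independent of $n$, in the relevant exponential sums.

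The Jacquet–Langlands correspondence transfers from $\mathrm{GL}_n$ a spectral gap of this strength. This controls the major arcs, by equidistribution of Hecke points as in [COU01]. For the minor arcs we prove a nearly optimal bound for a moment whose order is independent of $n$ (Proposition 4.3). We add one prime at a time, in the spirit of Linnik's $p$-adic treatment of Vinogradov's mean value theorem. We then move a large value of the sum along a Hecke orbit and apply the large sieve. Propagating a large Fourier coefficient along an orbit is an idea familiar from [BFLM11]. A different circle method on division algebras appears in [A+24].

**Structure of the article.** Section 2 constructs nonsingular local solutions. Section 3 bounds Fourier transforms of local orbits. Section 4 proves the equidistribution and mean value estimates. We prove Theorem B in Section 5 and Theorem A in Section 6.

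**Notation and conventions.** Throughout, $n\ge10^{16}$ and $r=\lfloor n/10\rfloor$. We write $\langle x,y\rangle=\mathrm{Trd}(xy)$ and $\mathrm{Ad}(g)x=gxg^{-1}$. The map $[x,\cdot\,]$ is skew for this form, so
$$[x,D]=Z_D(x)^\perp, \tag{1}$$
where $Z_D(x)$ is the centralizer (compare [LR94]). We let $L_0$ be the kernel of $\mathrm{Tr}_{L/F}$, and we identify its dual with $V=L/F$.

The adele ring is $\mathbb A$, and $\psi$ is a nontrivial character of $\mathbb A/F$. At a finite place $v$ we have the ring of integers $\mathcal O_v$, a uniformizer $\varpi_v$, and the residue cardinality $q_v$. Absolute values satisfy the product formula. Compact adelic quotients have volume one, and $\mathbb E$ denotes an average.

## 2. Local solutions.

In this section we show that $Y^\circ$ has points at all split places. When $\lambda=0$, we also find local choices of $L$ that work at the other places.

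**Split places.** Let $R$ be a field or a discrete valuation ring, with residue field $k$. We call $d\in M_n(R)$ *spread* if $\bar d-c$ has rank at least $n/2$ for all $c\in k$.

**Lemma 2.1.** *Every $d\in D\setminus F$ is spread over each splitting field of $D$, and over $\mathcal O_v$ for almost all $v$.*

*Proof.* The algebra $D$ is a free module over the field $F[d]=F[X]/(f)$, where $\deg f\geq2$. Freeness persists after extending scalars, and after reducing modulo almost any $v$. On $k[X]/(f)$ the kernel of $X-c$ has dimension at most one. So left multiplication by $\bar d-c$ on $M_n(k)$ has a kernel of dimension at most $n^2/2$. ∎

Fix four disjoint blocks of $r$ coordinates, numbered $1$ to $4$. Block $1$ consists of the first $r$ coordinates and block $4$ of the last $r$. For an $r\times r$ matrix $A$, let $A^{ij}$ be the $n\times n$ matrix with $A$ in position $(i,j)$ and zeros elsewhere.

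**Lemma 2.2.** *Let $d\in M_n(R)$ be spread. After conjugating $d$ by $\mathrm{GL}_n(R)$, every matrix $N=A^{12}+B^{34}$ satisfies*
$$\mathrm{Ad}(1+N)d=d+[N,d]-(AB)^{14}. \tag{2}$$

*Proof.* Let $U\subset k^n$ have dimension less than $n/2$. Suppose that $e$ and $\bar de$ are dependent modulo $U$ for all $e$. Then $\bar de\equiv c(e)e$ for $e\notin U$, and comparing $e$, $e'$ and $e+e'$ shows that $c(e)$ is a constant $c$. So $\bar d-c$ has image in $U$, a contradiction.

By induction we find $e_1,\dots,e_{2r}$ such that the $4r$ vectors $e_i,de_i$ are part of a basis of $R^n$. Take $e_1,\dots,e_r$ as block $1$, and $e_{r+1},\dots,e_{2r}$ as block $3$. Take $de_{r+1},\dots,de_{2r}$ as block $2$. For block $4$, take $r$ basis vectors other than these $4r$. Then the blocks $d_{21},d_{41},d_{43}$ vanish and $d_{23}=1$. Hence $NdN=(AB)^{14}$, and (2) follows since $N^2=0$. ∎

**Proposition 2.3.** *If $D$ splits at $v$, then $Y^\circ(F_v)\ne\emptyset$.*

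*Proof.* Choose a basis as in Lemma 2.2. We claim that there is $g\in \mathrm{SL}_n(F_v)$ such that $A\mapsto\mathrm{pr}(\mathrm{Ad}(g)A^{14})$ maps onto $L_0\otimes F_v$. This is a Zariski open condition on $g$, so we may work over an algebraic closure and take $L$ diagonal.

The image is then spanned by the coordinatewise products of the first $r$ columns $e_i$ of $g$ with the last $r$ rows $h_j$ of $g^{-1}$. Any two independent families with $h_je_i=0$ arise in this way. Let $f$ be a polynomial with $n$ distinct roots $z_l$, and take
$$e_i=(z_l^{\,i})_l\quad(0\le i<r),\qquad h_j=\bigl(z_l^{\,m_j}/f'(z_l)\bigr)_l .$$
Here the $m_j$ are $r$ distinct integers in $[0,n-1-r]$ such that the sums $i+m_j$ cover $[0,n-2]$. They exist because $r^2\ge n$. The vectors $(z_l^m/f'(z_l))_l$ with $0\le m\le n-2$ form a basis of the hyperplane of sum zero. This gives both $h_je_i=0$ and the claim.

Now put $B=s\cdot 1$ in (2). The map $A\mapsto \mathrm{pr}(\mathrm{Ad}(g(1+N))d)$ is affine. By the claim, it maps onto $\lambda+L_0\otimes F_v$ for all but finitely many $s\in F_v$. A preimage of $\lambda$ gives a point of $Y^\circ(F_v)$. ∎

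**Local division algebras.** Suppose that $D_v$ is a division algebra, so that $v$ is finite. Let $k$ be the residue field, of order $q$, and let $k_j$ be its extension of degree $j$. We can write $D_v=\bigoplus_{0\le s<n}E\,\Pi^s$, where $E/F_v$ is unramified of degree $n$, $\Pi^n=\varpi_v$, and $\Pi$ induces a generator $\sigma$ of $\mathrm{Gal}(E/F_v)$.

Let $\nu$ be the valuation with $\nu(\Pi)=1$, and let $\mathfrak P$ be the maximal ideal. Then $\mathrm{Trd}\,\mathfrak P^s=\varpi_v^{\lceil s/n\rceil}\mathcal O_v$. Every $z\ne0$ has a leading term $\beta\Pi^{\nu(z)}$ with $\beta\in k_n^\times$. We will use the identity
$$\mathrm{Ad}(1+y)z=z+[y,z]-[y,z]\,y(1+y)^{-1}. \tag{3}$$

**Lemma 2.4.** *Let $z\in D_v$ and $j\ge1$. For $0<i<n$, suppose that $b_i=[z,\Pi^i]$ is nonzero, with leading term $\beta_i\Pi^{w_i}$. Assume that:*

1. *the $\beta_i$ for which $w_i$ lies in any given class modulo $n$ are $k$-independent;*
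2. *$w_i<\nu(z)+i+j$ for all $i$;*
3. *$\langle z,\Pi^i\rangle\in\mathrm{Trd}\,\mathfrak P^{w_i+j}$ for all $i$.*

*Then some conjugate $z'$ of $z$ satisfies $\langle z',\Pi^i\rangle=0$ for $0<i<n$, and the $[z',\Pi^i]$ are linearly independent.*

*Proof.* Take $y=\eta\Pi^j$ with $\eta\in\mathcal O_E$. By (3) and condition 2, conjugation by $1+y$ preserves the leading terms of the $b_i$. It changes $\langle z,\Pi^i\rangle$ by $\langle y,b_i\rangle$ modulo $\mathrm{Trd}\,\mathfrak P^{w_i+j+1}$.

The quotient $\mathrm{Trd}\,\mathfrak P^{w_i+j}/\mathrm{Trd}\,\mathfrak P^{w_i+j+1}$ vanishes unless $n\mid w_i+j$. In that case it is $k$, and the class of $\langle y,b_i\rangle$ is $\mathrm{Tr}_{k_n/k}(\bar\eta\,\sigma^j\beta_i)$. By condition 1 we can choose $\eta$ so that the hypotheses hold for $j+1$. Iterate and pass to the limit. ∎

**Adapted elements.** Let $v$ be any place. We say that $x\in D_v$ is *adapted* to $d$ if $\langle d,x^i\rangle=0$ for $0\le i<n$, and the $[d,x^i]$ for $0<i<n$ are linearly independent.

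**Proposition 2.5.** *If $d\in D_v$ is noncentral and $\mathrm{Trd}\,d=0$, then there is an $x$ adapted to $d$ such that $F_v[x]$ is étale of degree $n$.*

*Proof.* Suppose first that $D_v=M_m(\Delta)$, with $\Delta$ a division algebra and $m\ge2$. We use the standard reduction of the diagonal (compare [Fil69, AR94]).

Since $d$ is noncentral, there is a $\Delta$-basis $e_1,\ e_2=de_1,\ e_3,\dots$, and in it $d_{11}=0$. If $m\geq 3$ and the lower right block of size $m-1$ is central, replacing $e_3$ by $e_3+e_1$ makes it noncentral. By induction, we may assume that for each $j\le m-2$ we have $d_{jj}=0$ and $d_{ij}\ne0$ for some $i>j$. In a basis $e,\ de-ea$, the last $2\times2$ block becomes $\left(\begin{smallmatrix}a&*\\1&t-a\end{smallmatrix}\right)$. Here $t$ is fixed, $\mathrm{Trd}\,t=0$, and $a\in\Delta$ is arbitrary.

Choose separable maximal subfields $L_1,\dots,L_m$ of $\Delta$ with $L_{m-1}\cap L_m=F_v$; a generic conjugate of $L_{m-1}$ will do for $L_m$. Then $L_{m-1}^\perp+L_m^\perp=F_v^\perp$, so we can arrange $a\perp L_{m-1}$ and $t-a\perp L_m$. Thus $d$ is orthogonal to the diagonal algebra $\prod L_i$. If $(l_i)\in\prod L_i$ commutes with $d$, then $l_m=l_{m-1}\in F_v$, and descending induction gives $l_j=l_m$ for all $j$. So any generator of $\prod L_i$ is adapted to $d$.

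Suppose now that $D_v$ is a division algebra. Choose $c\in F_v$ maximizing $m=\nu(d-c)$, and put $z=d-c$. We show that Lemma 2.4 applies to a conjugate of $z$.

*Case 1: $n\nmid m$.* Put $f=\gcd(m,n)$. Conjugation by $\mathcal O_E^\times$ moves the leading coefficient $\beta$ of $z$ through a whole fibre of the norm $k_n^\times\to k_f^\times$. For a nontrivial additive character $\chi$ of $k_f$, the sum of $\chi\circ\mathrm{Tr}_{k_n/k_f}$ over such a fibre has absolute value at most $(n/f)q^{(n-f)/2}$ [Del77, §7]. Hence at least $q^{n-f-1}-nq^{(n-f)/2}$ elements of the fibre have trace zero in $k$.

At most $nq^{n/3}$ elements lie in subfields of index at least three. The subfield of index two, if there is one, contains at most $q^{n/2}$ elements of the fibre, and at most two when $f=n/2$. So we may assume that $\beta$ has trace zero and generates $k_n$ over $k$. Then $w_i=m+i$ and $\beta_i=\beta-\sigma^i\beta$, and the lemma applies with $j=1$.

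*Case 2: $n\mid m$.* After scaling we may assume $m=0$. Let $\delta,\varepsilon,\varepsilon'\in k_n$ be the residues of the coefficients of $1,\Pi,\Pi^2$ in $z$. By the choice of $c$, the element $\rho=\sigma\delta-\delta$ is nonzero. By (3), conjugation by $1+\eta\Pi$ adds $\rho\bar\eta$ to $\varepsilon$. It adds to $\varepsilon'$ the sum of $-\rho\bar\eta\,\sigma\bar\eta$ and a $k$-linear function of $\bar\eta$. We claim that we can achieve
$$\mathrm{Tr}_{k_n/k}\,\varepsilon=\mathrm{Tr}_{k_n/k}\,\varepsilon'=0,\qquad \varepsilon-\sigma^i\varepsilon\notin k\rho\quad(0<i<n). \tag{4}$$

The polar form of $\mathrm{Tr}(\rho\bar\eta\,\sigma\bar\eta)$ has radical given by $\sigma(\rho)\sigma^2\bar\eta+\rho\bar\eta=0$, which has dimension at most two. So the two equations in (4) define a quadric in an affine hyperplane, with polar rank at least $n-4$. By the Gauss sum bound it has at least $q^{n-2}-q^{n/2+1}$ points. The other conditions exclude at most $nq^{n/2+1}$ points. This proves the claim.

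If $\sigma^i\delta\ne\delta$, then $w_i=i$. Otherwise $i\le n-2$ and $w_i=w_{i+1}=i+1$, with $\beta_i=\varepsilon-\sigma^i\varepsilon$ and $\beta_{i+1}=-\rho$. Thus conditions 1 and 2 hold with $j=2$. Condition 3 is automatic unless $w_i=n-1$. In that case $i\in\{n-2,n-1\}$, and it follows from (4).

Since $\mathrm{Trd}\,\Pi^i=0$ for $0<i<n$, in both cases some conjugate $x$ of $\Pi$ is adapted to $d$. It remains to make $x$ separable. The gradient of $\langle d,x^i\rangle$ in $x$ is $\sum_{a+b=i-1}x^adx^b$, whose commutator with $x$ is $[d,x^i]$. The gradient of $\mathrm{Trd}\,x$ is $1$. These $n$ gradients are therefore independent. So we can perturb $x$ to an adapted uniformizer with $\mathrm{Trd}\,x\neq0$. It generates a field of degree $n$ with nonzero trace, which is separable. ∎

## 3. Fourier transforms of local orbits.

In this section only, $F$ is a nonarchimedean local field and $\psi$ has conductor $\mathcal O$. We put $K=\mathrm{SL}_n(\mathcal O)$. Implied constants depend only on $n$.

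**Denominators.** For a square matrix $A$ over an algebraic extension of $F$, let $\mathrm{den}\,A$ be the maximum of $1$ and the absolute values of all its minors. If $A\in M_m(F)$, this is the order of the image of $A:\mathcal O^m\to(F/\mathcal O)^m$. It follows that $\mathrm{den}(A+B)\le\mathrm{den}A\cdot\mathrm{den}B$. Also, $\mathrm{den}$ does not increase under multiplication by integral matrices or passage to submatrices.

A class in $M_m(F/\mathcal O)$ with denominator $q^j$ is determined by its kernel, a sublattice of index $q^j$, and a map from the quotient to $(F/\mathcal O)^m$. There are at most $q^{mj}$ choices for each. Hence
$$\#\{A\in M_m(F/\mathcal O):\mathrm{den}A\le b\}\le 2b^{2m}. \tag{5}$$

For $\xi\in M_n(F)$ put
$$a(\xi)=\max_{y\in M_n(\mathcal O^{\mathrm{nr}})}\mathrm{den}[\xi,y].$$
This is a power of $q$. It is invariant under $\mathrm{GL}_n(\mathcal O)$-conjugation and under translation by $F+M_n(\mathcal O)$, and it equals $1$ only on $F+M_n(\mathcal O)$. Let $\mathrm{cor}\,\xi$ be the $(4,1)$ block of $\xi$. Taking $y$ to be the projector onto block $1$ shows that $a(\xi)\ge\mathrm{den}(\mathrm{cor}\,\xi)$. The next lemma is a converse on average.

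**Lemma 3.1.** *For $0\le t\le r$ we have $\ \mathbb E_{\kappa\in K}\,\mathrm{den}\bigl(\mathrm{cor}(\kappa^{-1}\xi\kappa)\bigr)^{-t}\ll a(\xi)^{-t/101}$.*

*Proof.* Put $a=a(\xi)$ and $\beta=r^2/(5n)$. It suffices to show that the corner lies in any given class of $M_r(F/\mathcal O)$ with probability $\ll a^{-\beta}$. Indeed, (5) then gives $\mathbb E\,\mathrm{den}^{-(2r+1)}\ll a^{-\beta}$. We conclude by Hölder's inequality, since $\beta/(2r+1)\ge1/101$.

The corner is $h\xi e$, where $e$ consists of the first $r$ columns of $\kappa$ and $h$ of the last $r$ rows of $\kappa^{-1}$. Choose $J\geq1$ with $\varpi^J\xi$ integral. Modulo $\varpi^J$, the pair $(e,h)$ is uniformly distributed among the pairs with $he=0$ whose reductions both have rank $r$. These form a proportion $\gg q^{-Jr^2}$ of all pairs. Drop the rank condition, and detect the other two conditions by characters. The probability is then
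$$\ll \mathbb E_{N\in M_r(\mathcal O)}\sum_{M}\bigl|\mathbb E_{e,h}\,\psi(\mathrm{Tr}(h\xi eN+heM))\bigr|=\mathbb E_N\sum_M(\mathrm{den}\,T_{N,M})^{-1}.$$
Here $M$ runs over $\varpi^{-J}M_r(\mathcal O)/M_r(\mathcal O)$, and $T_{N,M}$ is the operator $e\mapsto \xi eN+eM$.

Choose $y$ such that $B=[\xi,y]$ has denominator $a$. Since $T_{N,M}(ye)-yT_{N,M}(e)=BeN$, we have
$$\mathrm{den}(B\otimes N)\le(\mathrm{den}\,T_{N,M})^2 .$$
If $M_0$ minimizes $\mathrm{den}\,T_{N,M}$ for the given $N$, then subtracting $T_{N,M_0}$ gives
$$\mathrm{den}(M-M_0)^n\le(\mathrm{den}\,T_{N,M})^2 .$$
As $n/4\ge2r+1$, these inequalities and (5) show that the sum over $M$ is $\ll\mathrm{den}(B\otimes N)^{-1/4}$.

Let $j(N)$ be the $\lceil r/2\rceil$-th smallest valuation of an elementary divisor of $N$. Then $\mathrm{den}(B\otimes N)\ge\max(1,aq^{-nj(N)})^{r/2}$. If $j(N)\ge j$, the columns of $N$ modulo $\varpi^j$ lie in a free summand of rank $\rho=\lceil r/2\rceil-1$. This has probability $\ll q^{j\rho(r-\rho)-jr(r-\rho)}\le q^{-jr^2/4}$. Since $\beta\le r/8$, we obtain
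$$\mathbb E_N\,\mathrm{den}(B\otimes N)^{-1/4}\ll\sum_{j\ge0}q^{-jr^2/4}(aq^{-nj})^{-\beta}\ll a^{-\beta}.\qquad∎$$

**Decay estimates.** Let $d\in M_n(\mathcal O)$ be spread, and put $\alpha=\mathrm{diag}(\varpi^{-1}1_r,1_{n-2r},\varpi 1_r)$. Define
$$\omega(\xi)=\mathbb E_{g\in K}\,\psi\langle\xi,\mathrm{Ad}(g)d\rangle,\qquad \omega'(\xi)=\mathbb E_{g\in K\alpha K}\,\psi\langle\varpi^2\xi,\mathrm{Ad}(g)d\rangle .$$
Both are invariant under translation by $M_n(\mathcal O)$. Their absolute values are also invariant under translation by $F$.

**Proposition 3.2.** *We have $|\omega(\xi)|+|\omega'(\xi)|\ll a(\xi)^{-n/(2\cdot10^5)}$.*

*Proof.* To bound $\omega$ we may conjugate $d$ as in Lemma 2.2. Replace $g$ by $\kappa(1+N)$, and average over $A,B\in M_r(\mathcal O)$. By (2), the phase is an affine function of $(A,B)$ minus $\mathrm{Tr}(CAB)$, where $C=\mathrm{cor}(\kappa^{-1}\xi\kappa)$. The average over $B$ vanishes unless $CA$ lies in one particular class modulo $M_r(\mathcal O)$. This happens for a proportion at most $(\mathrm{den}\,C)^{-r}$ of the $A$. So Lemma 3.1 gives $|\omega(\xi)|\ll a(\xi)^{-r/101}$.

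Next, $\omega'(\xi)=\mathbb E_\kappa\,\omega(\varpi^2\alpha^{-1}\kappa^{-1}\xi\kappa\alpha)$, and the argument of $\omega$ has corner $C$. Hence
$$|\omega'(\xi)|\ll\mathbb E_\kappa(\mathrm{den}\,C)^{-r/101}\ll a(\xi)^{-r/101^2}.\qquad∎$$

**Corollary 3.3.** *The following estimates hold.*

1. *The sum of $|\omega'(\xi)|^{10^6}$ over $\xi\in M_n(F)/(F+M_n(\mathcal O))$ is $\ll1$.*
2. *Let $L\subset M_n(F)$ be an unramified étale algebra of degree $n$, with $L\cap M_n(\mathcal O)=\mathcal O_L$. The sum of $|\omega(\xi)|+|\omega'(\xi)|$ over the nonzero $\xi\in L/(F+\mathcal O_L)$ is $\ll q^{-2}$.*

*Proof.* Let $y_1,y_2$ generate the $\mathcal O$-algebra $M_n(\mathcal O)$. The class of $\xi$ is determined by the two $[\xi,y_i]$ modulo $M_n(\mathcal O)$. By (5), at most $4b^{4n}$ classes have $a(\xi)\le b$. Since $|\omega'|^{10^6}\ll a^{-5n}$, part 1 follows.

For part 2, diagonalize $\mathcal O_L$ over $\mathcal O^{\mathrm{nr}}$. Let $\xi_i$ be the eigenvalues of $\xi$, and put $a=a(\xi)$. Taking $y$ to be each of the $n$ cyclic shifts gives $\prod_{i,j}\max(1,|\xi_i-\xi_j|)\le a^n$. So some eigenvalue $c$ satisfies $\mathrm{den}(\xi-c)\le a$.

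The same holds for every Galois conjugate $c'$ of $c$, whence $|c-c'|^n\le a^2$. Put $c_0=\mathrm{Tr}_{F(c)/F}(zc)$, with $z$ integral of trace one. Then $|c_0-c|^n\le a^2$, so $\mathrm{den}(\xi-c_0)\le a^3$.

On $L$, the function $\mathrm{den}$ is the norm of the denominator ideal, and $\mathcal O_L$ has at most $n^j$ ideals of norm $q^j$. So at most $2(nq)^{3j}$ classes have $a(\xi)=q^j$. Now sum Proposition 3.2 over $j\ge1$. ∎

## 4. Exponential sums over Hecke orbits.

We return to the setting of Theorem B. Let $S$ be a finite set of places containing the archimedean ones and those where $D$ ramifies. For $v\notin S$, identify $D_v$ with $M_n(F_v)$ compatibly with the adelic structure, and put $K^S=\prod_{v\notin S}K_v$. We enlarge $S$ so that the following hold for all $v\notin S$:

- $\psi_v$ has conductor $\mathcal O_v$, and $q_v\ge2^n$;
- $d$ and $\lambda$ are integral at $v$, and $d$ is spread over $\mathcal O_v$;
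- $L_v$ is as in Corollary 3.3(2), and the sum there is at most $1/2$.

The quotient $X=G(F)\backslash G(\mathbb A)$ is compact. So we may also assume that $G(\mathbb A)=G(F)(C\times K^S)$ for a compact set $C\subset G(F_S)$.

Fix a smooth compactly supported function $w$ on $G(F_S)$, and let $P$ be large. The letter $I$ will denote a set of at most $400000$ places $v\notin S$ with $P\le q_v\le2P$. Implied constants may depend on all the fixed data, but not on $P$ or $I$.

Let $t_I$ be the idele equal to $\varpi_v^2$ at $v\in I$ and to $1$ elsewhere. Put $N_v=\#(K_v\alpha_vK_v/K_v)$, so that $N_v\ge q_v^{2r(n-r)}$. Define
$$\phi_I=w\otimes\bigotimes_{v\in I}N_v^{-1}1_{K_v\alpha_vK_v}\otimes\bigotimes_{v\notin S\cup I}1_{K_v},$$
$$\Theta_I(g,\eta)=\sum_{\gamma\in G(F)}\phi_I(g^{-1}\gamma)\,\psi\langle\eta,\mathrm{Ad}(\gamma)d\rangle\qquad(g\in G(\mathbb A),\ \eta\in D_{\mathbb A}/D).$$
For $v\notin I$ and $\delta\in G(F)$ we have
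$$\Theta_{I\cup\{v\}}(g,\eta)=\mathbb E_{h\in K_v\alpha_vK_v/K_v}\,\Theta_I(gh,\eta),\qquad \Theta_I(\delta g,\mathrm{Ad}(\delta)\eta)=\Theta_I(g,\eta). \tag{6}$$
Since $\Theta_\emptyset$ is bounded, the first identity gives $\Theta_I\ll1$.

**The spectral gap.** For $v\notin S$, put $T_vf(g)=\mathbb E_{h\in K_v\alpha_vK_v/K_v}f(gh)$.

**Lemma 4.1.** *On the $K_v$-invariant functions of mean zero in $L^2(X)$, the operator $T_v$ has norm $\ll q_v^{-n^2/30}$.*

*Proof.* The space $X$ is closed in the compact automorphic quotient of $D^\times$. So restrictions of vectors in irreducible unitary automorphic representations $\pi$ of $D^\times$ span a dense subspace of $L^2(X)$. The $K_v$-fixed vectors of $\pi_v$ are spanned by the spherical vectors of those unitary twists of $\pi_v$ that are unramified. These are eigenvectors of the self-adjoint operator $T_v$. It therefore suffices to bound the eigenvalues whose eigenvectors are nonconstant on $X$.

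By the global Jacquet–Langlands correspondence [Bad08, BRe10, BRo17], $\pi$ agrees at all split places with a discrete automorphic representation of $\mathrm{GL}_n$. By [MW89], the latter is the Langlands quotient of
$$\tau|\cdot|^{(m-1)/2}\times\dots\times\tau|\cdot|^{(1-m)/2}$$
for some $m\mid n$ and some unitary cuspidal $\tau$ on $\mathrm{GL}_{n/m}$.

If $m=n$, then $\pi_v$ is a character, and the restrictions to $X$ are constant by strong approximation. Otherwise $m\le n/2$. The Satake parameters of a generic unitary unramified representation have absolute value between $q_v^{-1/2}$ and $q_v^{1/2}$ [JS81]. So those of our twist of $\pi_v$ have absolute value between $q_v^{-n/4}$ and $q_v^{n/4}$.

By [Mac95, V.3], the eigenvalue of $T_v$ is $N_v^{-1}q_v^{r(n-r)}$ times a Hall–Littlewood polynomial in these parameters. Its coefficients are bounded in terms of $n$. Each of its monomials has at most $2r$ nonzero exponents, all equal to $\pm1$. So the eigenvalue is $\ll q_v^{-r(n-r)+rn/2}\le q_v^{-n^2/30}$. ∎

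**Equidistribution.** Put $B_v=M_n(\mathcal O_v)$ for $v\notin S$. For $v\in S$, let $B_v\subset D_v$ be a maximal order if $v$ is finite, and the unit ball of a Euclidean norm otherwise. For $\xi\in D_{\mathbb A}$ define
$$R_v=\{y\in B_v:[\xi_v,y]\in B_v\},\qquad H_v(\xi)=\frac{\mathrm{vol}\,B_v}{\mathrm{vol}\,R_v},\qquad H(\xi)=\prod_vH_v(\xi).$$
Let $I(\xi)$ be the set of $v\in I$ with $\xi_v\in F_v+M_n(\mathcal O_v)$. Finally, put
$$\Omega_I(\xi)=\int_{G(\mathbb A)}\phi_I(x)\,\psi\langle t_I\xi,\mathrm{Ad}(x)d\rangle\,dx .$$
This is the product of a factor at $S$, the $\omega'_v(\xi_v)$ for $v\in I$, and the $\omega_v(\xi_v)$ for the remaining $v$.

**Proposition 4.2.** *Uniformly in $g\in G(\mathbb A)$ and $\xi\in D_{\mathbb A}$,*
$$\Theta_I(g,t_I\mathrm{Ad}(g)\xi)=\Omega_I(\xi)+O\bigl(H(\xi)\,P^{-|I(\xi)|\,n^2/30}\bigr).$$

*Proof.* Let $\Psi$ be the integrand of $\Omega_I(\xi)$. The left side is $\sum_\gamma\Psi(g^{-1}\gamma)$. At $v\in I(\xi)$ the phase is constant on $K_v\alpha_vK_v$. Let $\Psi'$ be obtained from $\Psi$ by replacing $N_v^{-1}1_{K_v\alpha_vK_v}$ with $1_{K_v}$ at these places, keeping the constant. The error term is then $f(g)$, where
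$$f=\Bigl(\prod_{v\in I(\xi)}T_v\Bigr)f',\qquad f'(g)=\sum_\gamma\Psi'(g^{-1}\gamma)-\int\Psi' .$$
Since $f'\ll1$, Lemma 4.1 gives $\|f\|_2\ll P^{-|I(\xi)|n^2/30}$. To pass to a pointwise bound, we determine the scale on which $f$ varies.

For finite $v$, the set $R_v$ is an order. If $v\notin S$, then $\Psi'$ is left invariant under $J_v=K_v\cap R_v^\times$. The semisimple quotient of $R_v$ is a product of matrix algebras of total size at most $n$, so a proportion at least $2^{-n}$ of $R_v$ consists of units. Hence $[K_v:J_v]\le 2^nH_v(\xi)$. Either $H_v(\xi)=1$ and $J_v=K_v$, or $H_v(\xi)\ge q_v\ge2^n$. In both cases $[K_v:J_v]\le H_v(\xi)^2$.

If $v\in S$ is finite, we take $J_v=G(F_v)\cap(1+\varpi_v^cR_v)$ for a large constant $c$. This group has volume $\gg H_v(\xi)^{-1}$. Thus $f$ is right invariant under $J=\prod_vJ_v$.

If $F$ is a number field, give the Lie algebra of $G(F_\infty)$ the Euclidean norm
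$$\|Z\|_\xi^2=\|Z\|^2+\|[Z,\xi_\infty]\|^2 .$$
Its unit ball has volume $\gg\prod_{v\mid\infty}H_v(\xi)^{-1}$. Derivatives of $\Psi'$ of any fixed order along an orthonormal basis, taken on the left, are bounded independently of $\xi$. So the corresponding derivatives of $f$ satisfy the same $L^2$ bound as $f$.

By the Jacobi identity, the structure constants in this basis are bounded independently of $\xi$. In exponential coordinates, the invariant vector fields therefore form a uniformly smooth frame on a $\|\cdot\|_\xi$-ball $\mathcal B$ of fixed small radius. So Sobolev's inequality holds on $\mathcal B$, for the probability measure, with a uniform constant. In the function field case take $\mathcal B=\{0\}$.

The map $gJ\exp\mathcal B\to X$ has fibres of bounded size. We conclude that
$$|f(g)|\ll(\mathrm{vol}\,J\cdot\mathrm{vol}\,\mathcal B)^{-1/2}P^{-|I(\xi)|n^2/30}\ll H(\xi)P^{-|I(\xi)|n^2/30}.\qquad∎$$

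**A mean value estimate.** The frequencies of $\Theta_I$ lie in an affine hyperplane, within a box containing about $P^{2(n^2-1)|I|}$ rational points. The following bound is thus optimal, apart from the loss of $150$ primes.

**Proposition 4.3.** *Let $s=10^6$ and $m=|I|$. Uniformly in $g\in G(\mathbb A)$,*
$$\int_{D_{\mathbb A}/D}|\Theta_I(g,\eta)|^{sm}\,d\eta\ll P^{-2(n^2-1)(m-150)}.$$

*Proof.* An even moment is a weighted count of solutions, so we may replace $w$ by a nonnegative majorant. The bound is trivial for $m\le150$. For $m>150$ we argue by induction, writing $I=I'\cup\{v\}$. By (6) and Hölder's inequality, the integral is at most
$$\mathbb E_{h\in K_v\alpha_vK_v/K_v}\int|\Theta_{I'}(gh,\eta)|^{s(m-1)}\,|\Theta_I(g,\eta)|^s\,d\eta .$$

Fix $h$, and let $\Delta=\mathrm{Ad}(g_vh)M_n(\mathcal O_v)\subset D_v$. This lattice is self-dual, and it contains all frequencies of $\Theta_{I'}(gh,\cdot)$. So the first factor is invariant under translation by $\Delta$, and we may average the second factor over $\Delta$. Expanding the $s$-th power and using $w\ge0$ gives
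$$\mathbb E_{\delta\in\Delta}|\Theta_I(g,\eta+\delta)|^s\le\mathbb E_{\delta\in\Delta}|\Theta_I(g,\delta)|^s .$$

Write $\delta=t_I\mathrm{Ad}(g)\xi$, where $\xi$ lies in $\Lambda=\varpi_v^{-2}\mathrm{Ad}(h)M_n(\mathcal O_v)$ and vanishes at all other places. Then $M_n(\mathcal O_v)\subset\Lambda\subset\varpi_v^{-4}M_n(\mathcal O_v)$, so $H(\xi)\le q_v^{4n^2}$. Also $I(\xi)\supset I'$ has at least $150$ elements. Proposition 4.2 gives
$$\Theta_I(g,\delta)\ll|\omega'_v(\xi)|+P^{-n^2}.$$
The image of $\Lambda$ in $M_n(F_v)/(F_v+M_n(\mathcal O_v))$ has $q_v^{2(n^2-1)}$ elements. By Corollary 3.3(1), the average over $\Delta$ is therefore $\ll P^{-2(n^2-1)}$. The induction hypothesis, applied at $gh$, completes the proof. ∎

## 5. The Hasse principle.

By Chebotarev's theorem, the places inert in $L$ have positive Dirichlet density, so $\sum q_v^{-1}$ over them diverges. Hence for arbitrarily large $P$ there is a set $I$ of exactly $400000$ inert places with $P\le q_v\le2P$. We work with such $P$ and $I$ from now on.

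**Major arcs.** By double transitivity, $L\otimes_FL=L\times M$ with $M$ a field of degree $n(n-1)$. The $L$-bimodule $L^\perp$ is a line over $M$, which we identify with $M$. On it, $[\theta,\cdot\,]$ for $\theta\in L$ is multiplication by the image $\iota\theta\in M$ of $\theta\otimes1-1\otimes\theta$. This defines an injection $\iota:V\to M$.

For $y\in\mathbb A_M$ put $\mathrm{Ht}(y)=\prod_u\max(1,|y_u|_u)$, where $u$ runs over the places of $M$. Diagonalizing $L$ shows that $H(\xi)\asymp\mathrm{Ht}(\iota\xi)$ for $\xi\in V_{\mathbb A}$, with equality of the local factors outside $S$. Put
$$Q=P^{12000n^2},\qquad \mathfrak M=\{\xi\in V_{\mathbb A}:\mathrm{Ht}(\iota\xi)\le Q\}.$$
The major arcs are the image of $t_I\mathfrak M$ in $V_{\mathbb A}/V$. Let $\tilde L$ be a Galois closure of $L/F$.

**Lemma 5.1.** *Let $y_1,y_2,y_3\in\mathbb A_M$ satisfy $\mathrm{Ht}(y_i)\le Q$, and let $\sigma_i:M\to\tilde L$ be $F$-embeddings. If $P$ is large and $t_I\sum_i\pm\sigma_iy_i$ lies in $\tilde L$, then it is zero.*

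*Proof.* The product of its absolute values is
$$\ll\bigl(|t_I|\,Q^{3/(n(n-1))}\bigr)^{[\tilde L:F]}\le P^{(36001-800000)[\tilde L:F]} .$$
Now apply the product formula. ∎

In particular, $t_I\mathfrak M$ injects into $V_{\mathbb A}/V$.

**Proposition 5.2.** *If $\xi\in L_{\mathbb A}$ has image in $\mathfrak M$, then $\Theta_I(1,t_I\xi)=\Omega_I(\xi)+O(P^{-500n^2})$.*

*Proof.* Let $v\in I\setminus I(\xi)$. The extension $L_v/F_v$ is cyclic and unramified, so the automorphisms $\sigma$ with $\sigma\xi_v-\xi_v$ integral form a proper subgroup of its Galois group. Hence $H_v(\xi)\ge q_v^{n^2/2}$. There are thus at most $24000$ such places, and $|I(\xi)|\ge376000$. Apply Proposition 4.2. ∎

**Minor arcs.**

**Proposition 5.3.** *If the image of $\theta\in L_{\mathbb A}$ lies outside the major arcs, then $\Theta_I(1,\theta)\ll P^{-n^2/(2\cdot10^9)}$.*

*Proof.* Write $I=I_1\sqcup I_2$ with $|I_1|=3000$. Put $m=|I_2|$, $e=10^6m$ and $t_i=t_{I_i}$. Let $h$ run over representatives of $\prod_{v\in I_1}K_v\alpha_vK_v/K_v$. Their number $N$ satisfies $N\ge P^{6000r(n-r)}\ge P^{510n^2}$.

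Write $h=\delta_hg_h$ with $\delta_h\in G(F)$ and $g_h\in C\times K^S$. The $\delta_h$ are distinct. Put $\eta_h=\delta_h^{-1}\theta\delta_h$. By (6),
$$|\Theta_I(1,\theta)|^e\le N^{-1}\sum_h\ \sup_{g\in C}|\Theta_{I_2}(g,\eta_h)|^e. \tag{7}$$
By Sobolev's inequality on $G(F_S)$, the supremum is bounded by a constant times a finite sum of integrals $\int_{C'}|\Theta'(g,\eta_h)|^e\,dg$. Here $C'$ is a fixed compact set, and $\Theta'$ is defined like $\Theta_{I_2}$, with a derivative of $w$ in place of $w$.

For $g\in C'$, the trigonometric polynomial $f=\Theta'(g,\cdot)^{e/2}$ has frequencies in $t_2^{-1}B$, for a fixed compact set $B\subset D_{\mathbb A}$. Choose a compact neighbourhood $U$ of $0$ in $D_{\mathbb A}$ with $\mathrm{Re}\,\psi\langle U,B\rangle\ge1/2$. For large $P$, the set $t_2U$ injects into $D_{\mathbb A}/D$. The value $f(\eta)$ is the average over $\eta+t_2U$ of a trigonometric polynomial whose coefficients are at most twice as large as those of $f$. Cauchy–Schwarz gives the large sieve inequality
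$$\sum_h|f(\eta_h)|^2\le \frac{4\nu}{\mathrm{vol}(t_2U)}\int|f|^2 ,$$
where $\nu$ is the largest number of sets $\eta_h+t_2U$ with a common point modulo $D$. We have $\mathrm{vol}(t_2U)\gg P^{-2mn^2}$. So (7) and Proposition 4.3 yield
$$|\Theta_I(1,\theta)|^e\ll \nu\,P^{-510n^2+2mn^2-2(n^2-1)(m-150)}\le\nu\,P^{-200n^2}.$$
Since $e\le4\cdot10^{11}$, it remains to show that $\nu\ll1$.

Suppose that $\eta_h-\eta_{h'}\in D+t_2(U-U)$, and put $u=\delta_h\delta_{h'}^{-1}$. We claim that $u\in L$. Granting this, $u$ has norm one, so it is a unit at the inert places of $I_1$. It is bounded at $S$ and integral elsewhere. So $u$ lies in a fixed finite set, and $\nu\ll1$.

To prove the claim, suppose that the component $u^\perp\in L^\perp=M$ is nonzero. We have $[\theta,u]=\delta_h(\eta_h-\eta_{h'})\delta_{h'}^{-1}$. At $v\in I_1$, the matrices $\varpi_v\delta_h$ and $\varpi_v\delta_{h'}^{-1}$ are integral. Projecting to $L^\perp$, we find
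$$\iota(\theta)\,u^\perp\in M+t_2t_1^{-1}b,\qquad u^\perp=t_1^{-1}b',$$
with $b,b'$ in a fixed compact subset of $\mathbb A_M$. Thus
$$\iota\theta=\mu+t_Iy,\qquad\mu\in M,\quad y=b/(t_1b').$$
The product formula for $u^\perp$ gives
$$\mathrm{Ht}(y)\ll|t_1b'|^{-1}=|t_1|^{-2n(n-1)}\ll P^{12000n(n-1)},$$
where $|t_1|$ is the idele norm over $F$. So $\mathrm{Ht}(y)\le Q$ for large $P$.

The $F$-embeddings of $M$ in $\tilde L$ correspond to ordered pairs $i\ne j$ of embeddings of $L$. Let $\mu_{ij}$ be the images of $\mu$, and put $\mu_{ii}=0$. The images of $\iota\theta$ are the differences $\theta_i-\theta_j$, so Lemma 5.1 gives $\mu_{ij}+\mu_{jk}=\mu_{ik}$ for all $i,j,k$. These equations define the subspace $\iota V\subset M$, as one checks over $\tilde L$. Hence $\mu=\iota l$ for some $l\in V$, and $t_I^{-1}(\theta-l)\in\mathfrak M$. This contradicts the hypothesis on $\theta$. ∎

**Proof of Theorem B.** By hypothesis and Proposition 2.3, $Y^\circ(F_v)$ is nonempty for all $v$. So we may enlarge $S$ as in Section 4. Choose a point of $Y^\circ(F_S)$. Let $w\ge0$ be positive at this point, and supported in an arbitrarily small neighbourhood of it on which $g\mapsto\mathrm{pr}(\mathrm{Ad}(g)d)-\lambda$ is a submersion to $L_0\otimes F_S$. It suffices to prove that
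$$\mathcal N=\sum_{\gamma\in Y(F)}\phi_I(\gamma)=\int_{V_{\mathbb A}/V}\Theta_I(1,\theta)\,\psi(-\langle\theta,\lambda\rangle)\,d\theta$$
is nonzero for some $P$. By Propositions 5.2 and 5.3,
$$\mathcal N=|t_I|^{n-1}\int_{\mathfrak M}\Omega_I(\xi)\,\psi(-\langle t_I\xi,\lambda\rangle)\,d\xi+O\bigl(P^{-n^2/(2\cdot10^9)}\bigr). \tag{8}$$
We have $|t_I|^{n-1}\gg P^{-8\cdot10^5n}$, whereas $n^2/(2\cdot10^9)\ge5\cdot10^6n$. So the error term is $o(|t_I|^{n-1})$.

The integrand in (8) is a product of local factors. The pushforward of $w\,dg$ under our submersion has a smooth compactly supported density, which is positive at $0$. The factor at $S$ is the Fourier transform of this density. It is therefore integrable, with integral $\sigma_S>0$.

For $v\notin S$, give the lattice $V(\mathcal O_v)=\mathcal O_{L_v}/\mathcal O_v$ volume one. The factor at $v$ is invariant under this lattice and equals $1$ on it. Its $L^1$ norm on the complement is $O(q_v^{-2})$ and at most $1/2$, by Corollary 3.3(2). This holds whether or not $v\in I$. Hence the integral over all of $V_{\mathbb A}$ converges absolutely, and it is bounded away from zero uniformly in $P$.

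It remains to discard the complement of $\mathfrak M$. The $\xi$ with $\xi_v\notin V(\mathcal O_v)$ for some $v\in I$ contribute $O(P^{-2})$. At all other $\xi$ we have $|\Omega_I(\xi)|=|\Omega_\emptyset(\xi)|$. This is a fixed integrable function, so its integral over $\mathrm{Ht}(\iota\xi)>Q$ tends to zero. Therefore $\mathcal N\gg|t_I|^{n-1}$ for large $P$. ∎

## 6. Commutators.

We prove Theorem A in the following more precise form.

**Theorem 6.1.** *Let $D$ be a central division algebra of degree $n\ge10^{16}$ over a global field $F$, and let $d\in D$ have reduced trace zero. Then $d=[x,y]$ for some $x,y\in D$. If $d\notin F$, then $x$ can be chosen to generate a separable maximal subfield.*

*Proof.* Suppose first that $d\notin F$. At each place $v$ where $D$ ramifies, let $x_v$ be given by Proposition 2.5. Consider
$$\Phi(g,x)=\bigl(\langle\mathrm{Ad}(g)d,x^i\rangle\bigr)_{0<i<n}.$$
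It vanishes at $(1,x_v)$, where its differential in $g$ is $z\mapsto(\langle z,[d,x_v^i]\rangle)_i$. This linear map is surjective on $D_v$, and it vanishes on $F_v[x_v]$. Since $F_v[x_v]$ is étale, it contains an element of nonzero trace. So the map is already surjective on the Lie algebra of $G$. By the implicit function theorem, for every $x$ near $x_v$ the map $\Phi(\cdot,x)$ has a zero in $G(F_v)$ at which it is submersive.

Choose two further finite places, at which $D$ splits. At the first, let $x_v$ generate an unramified field of degree $n$. At the second, let $x_v$ generate the product of $F_v$ and an unramified field of degree $n-1$. By weak approximation in the vector space $D$, choose $x\in D$ close to all the $x_v$.

By Krasner's lemma, $L=F[x]$ is a separable maximal subfield whose Galois group contains an $n$-cycle and an $(n-1)$-cycle. This group is therefore doubly transitive. Theorem B with $\lambda=0$ now gives $\gamma\in G(F)$ with $\mathrm{Ad}(\gamma)d\in L^\perp$. By (1), we have $d\in[\gamma^{-1}x\gamma,D]$.

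Finally suppose that $d\in F^\times$. Then $F$ has characteristic $p$ dividing $n$. The extension $F'=F^{1/p}$ has degree $p$, and it has local degree $p$ at every place. It multiplies all local invariants of $D$ by $p$, so $D\otimes_FF'$ has index $n/p$. Hence $F'$ embeds in $D$. Let $x$ generate its image. On $Z_D(x)$ the reduced trace of $D$ factors through $\mathrm{Tr}_{F'/F}=0$. So $d\perp Z_D(x)$, and $d\in[x,D]$ by (1). ∎

**Remark 6.2.** Combined with the theorem of Amitsur and Rowen for algebras that are not division algebras, this shows that $\mathfrak{sl}_1(A)$ consists of single brackets for every central simple algebra $A$ of degree at least $10^{16}$ over a number field.
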